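\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Spectral gap for the interchange process\\ in a hypergraph with large edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Caputo conjectured that the interchange process on a weighted hypergraph has
the spectral gap of a single particle. For $2$-uniform hypergraphs this is
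Aldous's conjecture, proved by Caputo, Liggett and Richthammer. We prove it for
all $r$-uniform hypergraphs with $r\ge r_0$, where $r_0$ is an absolute
constant and the weights and the number of vertices are arbitrary. For every
hypergraph whose edges have at least $r_0$ vertices, we show that two unlabeled
particles determine the gap exactly. If the edges have at least three vertices,
a bounded number of labeled particles determine it. The main tool is a maximum
principle for eigenvectors viewed as multilinear forms.
\end{abstract}

\section{Introduction}
\subsection{Caputo's conjecture}
A weighted hypergraph $H$ on $[n]=\{1,\dots,n\}$ assigns a rate $w_A\ge0$ to
each $A\subset[n]$ with $|A|\ge2$. The sets of positive rate are its
\emph{edges}. All hypergraphs in this paper are connected. Put one labeled
particle on each vertex. In the \emph{interchange process}, or block shuffle,
each edge $A$ rings at rate $w_A$, and the particles on $A$ are then rearranged
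uniformly at random. Write $\lambda_{\IP}(H)$ for its spectral gap. A single
particle jumps from $x$ to $y$ at rate $\sum_{A\ni x,y}w_A/|A|$, and we write
$\lambda_{\RW}(H)$ for the gap of this walk. Eigenfunctions of the walk lift to
the interchange process, so $\lambda_{\IP}(H)\le\lambda_{\RW}(H)$.

\medskip\noindent
{\bf Problem} (Caputo; see \cite[Conjecture 1.7]{bc}). Show that equality holds
for every $H$.

\medskip\noindent
{\bf Discussion.} For graphs the question is due to Aldous. It was answered for
complete graphs in \cite{ds} and for trees in \cite{hj}. Morris \cite{morris}
and Starr and Conomos \cite{sc} showed that the ratio of the two gaps tends to
$1$ on large boxes in $\Z^d$. Caputo, Liggett and Richthammer \cite{clr} then
proved equality for all weighted graphs by means of their octopus inequality.

For hypergraphs, equality is known for some special families. Bristiel and
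Caputo \cite{bc} proved it when $w_A$ depends only on $|A|$. Alon, Kozma and
Puder \cite{akp} generalized the octopus inequality, and proved it when every
edge consists of a fixed set and at most two further vertices. They also
treated certain trees of hyperedges, and edges of size at least $n-1$.
Recently Caputo, Quattropani and Sau \cite{cqs} showed that two particles
determine the gap of the KMP model, a continuous relative of the block shuffle.
They list Caputo's conjecture as open.

\subsection{Results}
There are absolute constants $r_0$ and $k_0$ for which the following three
theorems hold, for every $n$ and every choice of rates.

\begin{theorem}\label{main}
Suppose that every edge of $H$ has at least $r_0$ vertices, and that
\begin{equation}\label{same}
\text{any two edges with more than one common vertex have the same size.}
\end{equation}
Then $\lambda_{\IP}(H)=\lambda_{\RW}(H)$. In particular, Caputo's conjecture
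holds for all $r$-uniform hypergraphs with $r\ge r_0$.
\end{theorem}

Condition \eqref{same} also covers linear hypergraphs, in which distinct edges
share at most one vertex. We use it for only one irreducible representation of
the symmetric group. Without it we have the following.

\begin{theorem}\label{two}
Suppose that every edge of $H$ has at least $r$ vertices, where $r\ge r_0$.
Then $\lambda_{\IP}(H)$ equals the spectral gap of the process obtained by
following two unlabeled particles. Moreover,
\[
\lambda_{\IP}(H)\ge\Bigl(1-\frac1{r-1}\Bigr)\lambda_{\RW}(H).
\]
\end{theorem}

\begin{theorem}\label{bounded}
Suppose that every edge of $H$ has at least three vertices. Then
$\lambda_{\IP}(H)$ equals the spectral gap of the process obtained by following
$\min(k_0,n)$ labeled particles.
\end{theorem}

The arguments of \cite{hj,morris,clr,akp} remove one vertex at a time. We
instead write an eigenvector as a multilinear form and look at a point where it
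is largest. From that point we build a test function for the random walk, and
we compare the two processes one edge at a time. Polynomial eigenfunctions are
also central in \cite{cqs}, and Theorem \ref{two} is an analogue for
permutations of the two-particle theorem and the gap comparison proved there.

\begin{remark}
We do not prove the full conjecture. For hypergraphs with large edges, what
remains is the representation $(n-2,2)$ when \eqref{same} fails. Our method
does not handle edges of size two, so it complements \cite{clr} and does not
reprove it. We have not computed $r_0$ or $k_0$; the value of $r_0$ given by
the proof is very large.
\end{remark}

\noindent
{\bf Connection to simple exclusion.} Following the set of vertices occupied by
$m$ of the particles, $1\le m\le n-1$, gives the exclusion process on $H$. Its
mixing time was studied by Connor and Pymar \cite{cp}. Its gap lies between
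$\lambda_{\IP}(H)$ and $\lambda_{\RW}(H)$. Under the hypotheses of Theorem
\ref{main}, this gap is therefore the same for all $m$.

\section{Background}
Let $v=(v_x)_{x\in[n]}$ take values in a real or complex Hilbert space. Write
$\bar v_A$ for its average over $A$ and $\bar v$ for its average over $[n]$.
Let $\Pi_Av$ be the function equal to $\bar v_A$ on $A$ and to $v$ elsewhere.
Define
\[
V_A(v)=\sum_{x\in A}|v_x-\bar v_A|^2=\frac1{2|A|}\sum_{x,y\in A}|v_x-v_y|^2,
\qquad V(v)=V_{[n]}(v).
\]
The variance that remains after averaging over $A$ is
\[
R_A(v)=V(v)-V_A(v)=\sum_{x\in[n]}|(\Pi_Av)_x-\bar v|^2 .
\]
The walk has generator $-\sum_Aw_A(I-\Pi_A)$. Its Poincar\'e inequality,
applied to each coordinate, gives
\begin{equation}\label{poincare}
\sum_Aw_AV_A(v)\ge\lambda_{\RW}V(v).
\end{equation}

In any representation of $S_n$, let $P_A$ be the average of the permutations
supported in $A$, and let $\cL=\sum_Aw_A(I-P_A)$. The generator of the
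interchange process is $-\cL$ in the regular representation. We need some
standard facts, for which see \cite{fh}. The irreducible representations are
indexed by partitions $\tau=(\tau_0\ge\dots\ge\tau_\nu>0)$ of $n$. Call
$k=n-\tau_0$ the \emph{level} of $\tau$, and of the eigenvalues of $\cL$ in
$\tau$. Note that $\nu\le k$. The spectrum for $m$ labeled particles consists
of the eigenvalues of level at most $m$. Thus $\lambda_{\RW}$ is the least
eigenvalue of level one, and $\lambda_{\IP}$ is the least eigenvalue of
positive level. For $n\ge4$, two unlabeled particles correspond to $(n)$,
$(n-1,1)$ and $(n-2,2)$.

By Schur--Weyl duality, $\tau$ is realized on the following space $\cF_\tau$ of
highest weight vectors. Index the coordinates of $\C^{\nu+1}$ by $0,\dots,\nu$.
Then $\cF_\tau$ consists of the $n$-linear forms $f$ on $\C^{\nu+1}$ such that
\begin{equation}\label{weight}
f(B\psi_1,\dots,B\psi_n)=\Bigl(\prod_{i=0}^\nu B_{ii}^{\tau_i}\Bigr)
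f(\psi_1,\dots,\psi_n)
\end{equation}
for all invertible lower triangular matrices $B$. The group acts by permuting
the arguments. A form $f\in\cF_\tau$ is determined by the polynomial
\[
\widehat f(\theta)=f\bigl((1,\theta_1),\dots,(1,\theta_n)\bigr),
\qquad\theta_x\in\C^\nu .
\]
By \eqref{weight}, $\widehat f$ is homogeneous of degree $k$, and it is
unchanged when the same vector is added to every $\theta_x$.

When an edge $A$ is fixed, we write
\[
a=|A|,\qquad\gamma=\frac1a-\frac1n .
\]
Thus $V(\one_A)=a^2\gamma$. For a homogeneous polynomial $E$ on $\C^\nu$, put
$\|E\|=\max_{|u|=1}|E(u)|$. The notation $u\cdot\eta$ means $\sum_iu_i\eta_i$.

\section{Main result}
We start with the criterion that will be applied at every level above two.

\begin{proposition}\label{criterion}
Let $f\in\cF_\tau$ satisfy $\cL f=\mu f$ and $f(\psi)=1$, where
$\psi=(\psi_1,\dots,\psi_n)$. Suppose that there is a nonconstant $v$ such that
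\begin{equation}\label{goal}
|(P_Af)(\psi)|\le\frac{R_A(v)}{V(v)}\qquad\text{for every edge }A.
\end{equation}
Then $\mu\ge\lambda_{\RW}$.
\end{proposition}
\begin{proof}
Evaluate the eigenvalue equation at $\psi$, take real parts and use
\eqref{poincare}:
\[
\mu=\sum_Aw_A\bigl(1-\re(P_Af)(\psi)\bigr)
\ge\sum_Aw_A\frac{V_A(v)}{V(v)}\ge\lambda_{\RW}.\qedhere
\]
\end{proof}

Symmetrizing a form over $A$ is nearly the same as averaging its arguments over
$A$. The next lemma bounds the error in terms of $\gamma$.

\begin{lemma}\label{expand}
Let $\tau$ have level $k\ge1$. Let $h\in\cF_\tau$ be symmetric in the arguments
indexed by $A$, and suppose that $|\widehat h(\theta)|\le V(\theta)^{k/2}$ for
all $\theta$. Let $p\in(\C^\nu)^n$ take a constant value $p_A$ on $A$. Given
$c_x\in\C$ and $q_x\in\C^\nu$ for $x\in A$, put
\[
\psi_x=c_x(1,p_A)+(0,q_x)\quad(x\in A),\qquad\psi_x=(1,p_x)\quad(x\notin A).
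\]
Let $E_j(u)$ be the part of degree $j$ of $\prod_{x\in A}(c_x+u\cdot q_x)$. Then
\[
|h(\psi)|\le|E_0|\,V(p)^{k/2}
+(8k)^k\sum_{j=1}^k\|E_j\|\,V(p)^{(k-j)/2}\gamma^{j/2}.
\]
\end{lemma}
\begin{proof}
For $0\le j\le a$, define a symmetric $j$-linear form
$T_j(\zeta_1,\dots,\zeta_j)$ on $\C^\nu$ as follows. Evaluate $h$ with
$(0,\zeta_1),\dots,(0,\zeta_j)$ in $j$ of the positions in $A$, and with
$(1,p_x)$ in every other position $x$. By multilinearity,
\begin{align}
h(\psi)&=\sum_{J\subset A}\Bigl(\prod_{x\in A\setminus J}c_x\Bigr)
T_{|J|}\bigl((q_x)_{x\in J}\bigr),\label{sumJ}\\
\widehat h(p+z\zeta\one_A)&=\sum_j\binom aj z^j\,T_j(\zeta,\dots,\zeta).
\label{line}
\end{align}
In particular $T_j=0$ for $j>k$. The term $J=\emptyset$ in \eqref{sumJ} is
$E_0\widehat h(p)$, which has modulus at most $|E_0|V(p)^{k/2}$.

Let $1\le j\le\min(a,k)$ and $|\zeta|=1$. The left side of \eqref{line} has
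modulus at most $(\sqrt{V(p)}+a\sqrt\gamma\,|z|)^k$. Apply Cauchy's estimate on
the circle where these two summands are equal. (If one of $V(p),\gamma$
vanishes, replace it by a positive number and take a limit.) Since
$\binom aj\ge(a/j)^j$, we get
\begin{equation}\label{Tj}
|T_j(\zeta,\dots,\zeta)|\le(2k)^kV(p)^{(k-j)/2}\gamma^{j/2}.
\end{equation}

The terms of \eqref{sumJ} with $|J|=j$ add up to the contraction of $T_j$ with
the symmetric tensor whose polynomial is $E_j$. Symmetric tensors of order $j$
on $\C^\nu$ form a space of dimension $N=\binom{\nu+j-1}{j}\le4^k$. By Schur's
lemma for the unitary group, the squared Euclidean norm of such a tensor is $N$
times the mean square modulus of its polynomial on the unit sphere. By
Cauchy--Schwarz, the modulus of the contraction is therefore at most
$4^k\|E_j\|$ times the right side of \eqref{Tj}.
\end{proof}

To absorb this error we shall include a nonnegative coordinate in the test
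function. Averaging over $A$ cannot remove all the variance of a nonnegative
function concentrated on $A$, unless $A=[n]$.

\begin{lemma}\label{mass}
Let $\rho:[n]\to[0,\infty)$ have sum $M$, and let $\sigma=\sum_{x\notin A}\rho_x$.
Then $R_A(\rho)+M\sigma\ge M^2\gamma/4$.
\end{lemma}
\begin{proof}
We may assume $a<n$. The sum of $\rho-\bar\rho$ over $A$ is
$\Delta=Ma\gamma-\sigma$, and its sum over the complement is $-\Delta$. Hence
\[
R_A(\rho)\ge\frac{\Delta^2}a+\frac{\Delta^2}{n-a}=\frac{\Delta^2}{a^2\gamma}.
\]
If $\sigma\le Ma\gamma/2$, this is at least $M^2\gamma/4$. Otherwise
$M\sigma\ge M^2a\gamma/2$.
\end{proof}

We can now deal with any fixed level above two.

\begin{lemma}\label{middle}
For every $k\ge3$ there is a number $r(k)$ with the following property. If all
edges have at least $r(k)$ vertices, then all eigenvalues of level $k$ are at
least $\lambda_{\RW}$.
\end{lemma}
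\begin{proof}
Let $f$ be an eigenvector of level $k$. Choose $\theta$ to maximize
$|\widehat f|$ subject to $\bar\theta=0$ and $\sum_x|\theta_x|^2=1$, and scale
$f$ so that $\widehat f(\theta)=1$. Homogeneity and translation invariance give
$|\widehat f|\le V^{k/2}$ everywhere. Since $V$ is invariant under
permutations, the same bound holds for the polynomial of $P_Af$. We shall
verify \eqref{goal} for
\[
\psi_x=(1,\theta_x),\qquad v_x=\bigl(\theta_x,\ \rho_x/\sqrt{20}\bigr),
\qquad\text{where }\rho_x=|\theta_x|^2 .
\]

Fix an edge $A$. Put $p=\Pi_A\theta$, $q=\theta-p$ and $s=V(p)=R_A(\theta)$.
Then $\sum_{x\in A}q_x=0$ and $\sum_{x\in A}|q_x|^2=1-s$. Apply Lemma
\ref{expand} to $h=P_Af$ with all $c_x=1$, so that $E_0=1$ and $E_1=0$. From
$|1+z|^2\le\exp(2\re z+|z|^2)$ we obtain
\[
\prod_{x\in A}|1+u\cdot q_x|\le\exp\bigl((1-s)|u|^2/2\bigr).
\]
Cauchy's estimate gives $\|E_j\|\le\sqrt e\,(1-s)^{j/2}\le2(1-s)$ for $j\ge2$.
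Put $K=2k(8k)^k$. Since $k\ge3$,
\begin{align}
|(P_Af)(\psi)|&\le s^{3/2}+K(1-s)\gamma(\sqrt s+\sqrt\gamma)\notag\\
&\le s+(1-s)\Bigl(2K\sqrt\gamma\,(s+\gamma)-\frac s2\Bigr).\label{upper}
\end{align}

We next bound the right side of \eqref{goal}. The function $\rho$ has sum $1$,
and its sum outside $A$ is at most $s$. So $V(\rho)\le1$, and Lemma \ref{mass}
gives $R_A(\rho)\ge\gamma/4-s$. Also $|\rho_x-\rho_y|\le2|\theta_x-\theta_y|$,
so $V_A(\rho)\le4(1-s)$. Therefore
\begin{equation}\label{lower}
\frac{R_A(v)}{V(v)}-s=\frac{(1-s)R_A(\rho)-sV_A(\rho)}{20+V(\rho)}
\ge\frac{(1-s)(\gamma/4-5s)}{20+V(\rho)}
\ge(1-s)\Bigl(\frac\gamma{160}-\frac s4\Bigr).
\end{equation}
If $a\ge r(k):=(320K)^2$, then $2K\sqrt\gamma\le1/160$, and \eqref{upper} and
\eqref{lower} imply \eqref{goal}.
\end{proof}

Since $r(k)$ grows with $k$, high levels need another argument. It is based on
the fact that a nonzero complex symmetric trilinear form attains its norm only
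at collinear vectors \cite{hkwgg,cr}. We include a proof of the version we use.

\begin{lemma}\label{triple}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let
$T$ be a symmetric trilinear form on a complex Hilbert space, with $|T|\le1$ on
triples of unit vectors. Then for all unit vectors $x,y,z$,
\[
|T(x,y,z)|\le1-\delta\bigl(1-|\langle x,y\rangle|^2\bigr).
\]
\end{lemma}
\begin{proof}
We first show that unit vectors $u,z$ with $|T(u,u,z)|=1$ are collinear.
Multiply $T$ by a phase so that $T(u,u,z)=1$. Suppose $z=z_0u+z_1u'$, where
$u'$ is a unit vector orthogonal to $u$ and $z_1>0$. A functional of norm at
most $1$ that equals $1$ at a unit vector is the inner product with that
vector. Applying this to $T(u,u,\cdot)$ and $T(u,\cdot,z)$ gives
$T(u,u,u')=z_1$ and $T(u,u',z)=0$. It follows that $T(u,u',u')=-z_0$. The cubic
$t\mapsto T(u+tu',u+tu',u+tu')$ thus has mean square modulus at least
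$9z_1^2+9|z_0|^2=9$ on the circle $|t|=1$. But its squared modulus there is at
most $8$, a contradiction.

Consequently there is an absolute constant $\delta_0\in(0,1)$ such that
\[
\min\bigl(|T(u,u,z)|,\,|T(u',u',z)|\bigr)\le1-\delta_0
\]
for all orthonormal $u,u'$ and all unit $z$. Indeed, only the span of $u,u',z$
matters, so we may work in $\C^3$. There the admissible $(T,u,u',z)$ form a
compact set on which the minimum is always less than $1$.

We may assume that $x,y$ are not collinear and, after changing a phase, that
$\langle x,y\rangle\ge0$. Write $x=\alpha u+\beta u'$ and
$y=\alpha u-\beta u'$, with $u,u'$ orthonormal, $\alpha\ge\beta>0$ and
$\alpha^2+\beta^2=1$. Then
\[
|T(x,y,z)|=|\alpha^2T(u,u,z)-\beta^2T(u',u',z)|\le1-\delta_0\beta^2 .
\]
As $1-|\langle x,y\rangle|^2=4\alpha^2\beta^2\le4\beta^2$, we can take
$\delta=\delta_0/4$.
\end{proof}

\begin{lemma}\label{high}
There is an absolute constant $k_0\ge3$ with the following property. If all
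edges have at least three vertices, then all eigenvalues of level greater than
$k_0$ are at least $\lambda_{\RW}$.
\end{lemma}
\begin{proof}
Let $f\in\cF_\tau$ be an eigenvector of level $k$. All lower bounds imposed on
$k$ below depend only on $\delta$. This time we choose $\psi$ to maximize $|f|$
over $n$-tuples of unit vectors. We fix the phases so that
$\psi_x=(c_x,\eta_x)$ with $c_x\ge0$, and scale $f$ so that $f(\psi)=1$. The
test function is $v_x=\psi_x\psi_x^*$, with the Hilbert--Schmidt norm.

Its mean is found by the first variation argument of Kempf and Ness \cite{kn}.
For a complex lower triangular matrix $X$ and real $t$, \eqref{weight} and
maximality give
\[
\exp\Bigl(2t\sum_i\tau_i\re X_{ii}\Bigr)\le\prod_x|e^{tX}\psi_x|^2 ,
\]
with equality at $t=0$. Differentiating there shows that the Hermitian matrix
$S=\sum_xv_x-\diag(\tau)$ satisfies $\re\tr(XS)=0$ for every such $X$. Hence
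\begin{equation}\label{moment}
\sum_xv_x=\diag(\tau).
\end{equation}
It follows that $V(v)=n-\sum_i\tau_i^2/n$. Since
$\tau_0^2\le\sum_i\tau_i^2\le n\tau_0$, we have $k\le V(v)\le2k$.

Fix an edge $A$, and put $h=P_Af$, $R=R_A(v)$ and $s=R/V(v)$. Then $|h|\le1$ on
tuples of unit vectors. By Proposition \ref{criterion}, it suffices to prove
$|h(\psi)|\le s$.

\medskip\noindent
{\bf Case 1:} $s\ge e^{-\delta k/8}$.
Choose $\lfloor a/3\rfloor$ disjoint triples $(x_i,y_i,z_i)$ in $A$. Let $N_i$
be the maximum of $|h|$ over tuples of unit vectors that agree with $\psi$ on
the first $i$ triples. The form $h$ is symmetric in each triple, so Lemma
\ref{triple} gives
\[
N_i\le\Bigl(1-\frac\delta2|v_{x_i}-v_{y_i}|^2\Bigr)N_{i-1}.
\]
Here we used $|v_x-v_y|^2=2(1-|\langle\psi_x,\psi_y\rangle|^2)$. If the triples
are chosen uniformly at random, then $\frac12|v_{x_i}-v_{y_i}|^2$ has mean
$V_A(v)/(a-1)$. Moreover $\lfloor a/3\rfloor/(a-1)\ge1/4$ for $a\ge3$. So some
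choice of triples yields
\[
|h(\psi)|\le e^{-\delta V_A(v)/4}\le e^{-\delta k(1-s)/4}.
\]
If $s\le1/2$, this is at most $e^{-\delta k/8}\le s$. If $s\ge1/2$ and
$\delta k\ge8$, it is at most $e^{-2(1-s)}\le s$.

\medskip\noindent
{\bf Case 2:} $s<e^{-\delta k/8}$.
If $A=[n]$, then $h=0$ because $\tau$ is nontrivial. Otherwise, take
$y\notin A$. By \eqref{moment},
\[
\sqrt R\ge|v_y-\bar v|\ge\psi_y^*(v_y-\bar v)\psi_y\ge1-\tau_0/n=k/n .
\]
Also $R\le2ks\le1/16$ for large $k$. Put $\rho_x=|\eta_x|^2=1-c_x^2$ and
$\xi_x=c_x\eta_x$. Column $0$ of $v_x$ is $(1-\rho_x,\xi_x)$, and row $0$ is its
conjugate. Therefore
\[
\sum_x\rho_x=k,\qquad\bar\xi=0,\qquad R_A(\rho)+2R_A(\xi)\le R.
\]
In particular $(\Pi_A\rho)_x\le k/n+\sqrt R\le1/2$ for every $x$. This gives
\[
\sum_{x\notin A}\rho_x\le2\sum_{x\notin A}|\xi_x|^2\le R,
\]
and Lemma \ref{mass} now yields $\gamma\le4(k+1)R/k^2\le2R$.

Define
\[
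p_x=\frac{(\Pi_A\xi)_x}{1-(\Pi_A\rho)_x}\quad(x\in[n]),\qquad
q_x=\eta_x-c_xp_x\quad(x\in A).
\]
Then $V(p)\le\sum_x|p_x|^2\le4R_A(\xi)\le2R$. Outside $A$ we have
$\psi_x=c_x(1,p_x)$ with $0<c_x\le1$, and dropping these factors $c_x$ cannot
decrease $|h(\psi)|$. On $A$, the function $p$ has the constant value
$p_A=\sum_Ac_x\eta_x/\sum_Ac_x^2$, and $\psi_x=c_x(1,p_A)+(0,q_x)$. Thus
$\sum_Ac_xq_x=0$ and $\sum_A|q_x|^2\le\sum_A|\eta_x|^2\le k$. From
$|c_x+z|^2\le\exp(2c_x\re z+|z|^2)$ we get
\[
\prod_{x\in A}|c_x+u\cdot q_x|\le e^{k/2}\qquad(|u|\le1).
\]
So all the polynomials $E_j$ of Lemma \ref{expand} have norm at most $e^{k/2}$.

To apply that lemma we must still bound $\widehat h$. If $\bar\theta=0$ and
$V(\theta)=k$, then
\[
|\widehat h(\theta)|\le\prod_x(1+|\theta_x|^2)^{1/2}\le e^{k/2}\le k^{k/2}.
\]
By homogeneity and translation invariance, $|\widehat h|\le V^{k/2}$
everywhere. Since $V(p)$ and $\gamma$ are both at most $2R\le4ks$, Lemma
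\ref{expand} gives
\[
|h(\psi)|\le(k+1)(8k)^k(4eks)^{k/2}
\le s\cdot(k+1)(8k)^k(4ek)^{k/2}e^{-\delta k(k-2)/16}.
\]
The factor multiplying $s$ is less than $1$ for large $k$.
\end{proof}

\begin{remark}
Lemma \ref{triple} has no bilinear analogue: the form $x_1y_2+x_2y_1$ attains
its norm at a pair of orthogonal vectors. This is why edges of size two are
excluded.
\end{remark}

It remains to treat level two. The representation $(n-2,1,1)$ can be realized
on real antisymmetric $n\times n$ matrices with zero row sums, and $(n-2,2)$ on
real symmetric matrices with zero diagonal and zero row sums. Permutations act
on rows and columns simultaneously. In parts (a) and (c) below, the test
function is built from the rows of the matrix. For graphs, Alon \cite{alon}
uses such one-variable sections, extended by zero where two particles would
coincide. In (c) we fill in these values by averaging.

\begin{lemma}\label{leveltwo}
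Suppose that every edge has at least $r\ge10$ vertices, and let $\mu$ be an
eigenvalue of $\cL$ in the representation $\tau$.
\begin{enumerate}
\item[(a)] If $\tau=(n-2,1,1)$, then $\mu\ge\lambda_{\RW}$.
\item[(b)] If $\tau=(n-2,2)$, then $\mu\ge(1-\frac1{r-1})\lambda_{\RW}$.
\item[(c)] If $\tau=(n-2,2)$ and \eqref{same} holds, then $\mu\ge\lambda_{\RW}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the matrix $f$ be an eigenvector, and write $|f|$ for its Hilbert--Schmidt
norm. Each $P_A$ is an orthogonal projection, so
\begin{equation}\label{energy}
\mu|f|^2=\sum_Aw_A|f-P_Af|^2 .
\end{equation}

(a) Here $P_Af=\Pi_Af\Pi_A$. Let $v_x$ be row $x$ of $f$. Then $V(v)=|f|^2$ and
\[
|f-P_Af|^2=|f|^2-|\Pi_Af\Pi_A|^2\ge|f|^2-|\Pi_Af|^2=V_A(v).
\]
Now use \eqref{energy} and \eqref{poincare}.

(b) Here $P_Af=\Pi_Af\Pi_A-m(I-\Pi_A)$, where
$m=\langle\one_A,f\one_A\rangle/(a(a-1))$. Scale $f$ so that it has operator
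norm $1$ and $f\theta=\theta$ for some real unit vector $\theta$. Then
$\bar\theta=0$ and $|m|\le1/(r-1)$. Hence
\[
\langle\theta,(P_Af)\theta\rangle\le R_A(\theta)+\frac{V_A(\theta)}{r-1}
=1-\Bigl(1-\frac1{r-1}\Bigr)V_A(\theta).
\]
Since $\mu=\sum_Aw_A\bigl(1-\langle\theta,(P_Af)\theta\rangle\bigr)$, the claim
follows from \eqref{poincare}.

(c) For an edge $A$ and any vertex $y$, let $m_A(y)$ be the average of $f(x,y)$
over $x\in A\setminus\{y\}$. For $x\in A$ and $z\notin A$, put
$e_A(x,z)=f(x,z)-m_A(z)$. Define
\[
\sigma_A(x)=\sum_{z\notin A}e_A(x,z)^2,\qquad
\sigma_A=\sum_{x\in A}\sigma_A(x),\qquad
U_A=\sum_{\substack{x,y\in A\\x\ne y}}\bigl(f(x,y)-m_A(y)\bigr)^2 .
\]
The entries with exactly one index in $A$ contribute $2\sigma_A$ to
$|f-P_Af|^2$. The matrix $P_Af$ is constant on the off-diagonal entries of
$A\times A$, so these contribute at least $U_A$. Thus
\begin{equation}\label{split}
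|f-P_Af|^2\ge2\sigma_A+U_A .
\end{equation}

Put $W_y=\sum_{A\ni y}w_A$ and $D_y=W_y^{-1}\sum_{A\ni y}w_Am_A(y)$. Let $v_x$
be row $x$ of $f+\diag(D)$. Computing variances column by column, we find
\[
V(v)=|f|^2+\Bigl(1-\frac1n\Bigr)\sum_yD_y^2,\qquad
V_A(v)=\sigma_A+U_A+\frac{a-1}a\sum_{y\in A}\bigl(D_y-m_A(y)\bigr)^2 .
\]
By \eqref{poincare}, \eqref{energy} and \eqref{split}, it is therefore enough
to prove
\begin{equation}\label{diagonal}
\sum_y\sum_{A\ni y}w_A\bigl(D_y-m_A(y)\bigr)^2\le\sum_Aw_A\sigma_A .
\end{equation}

Let $A,B$ be distinct edges containing $y$, of sizes $a,b$. Put
$A'=A\setminus B$ and $B'=B\setminus A$. By \eqref{same}, either $a=b$ or
$A\cap B=\{y\}$. In both cases
\[
t:=\frac{|A'|}{a-1}=\frac{|B'|}{b-1}\in(0,1].
\]
When a set appears as an argument of $f$, $e_A$ or $e_B$, we mean the average
over that set. Any terms indexed by $(A\cap B)\setminus\{y\}$ cancel in
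$m_A(y)-m_B(y)$. Using also $f(A',B')=f(B',A')$, we obtain
\begin{align*}
m_A(y)-m_B(y)&=t\bigl(f(y,A')-f(y,B')\bigr)\\
&=t\bigl(e_B(y,A')-e_B(B',A')-e_A(y,B')+e_A(A',B')\bigr).
\end{align*}
By Cauchy--Schwarz,
\[
t^2e_A(y,B')^2\le\frac{t^2\sigma_A(y)}{|B'|}\le\frac{\sigma_A(y)}{r-1},\qquad
t^2e_A(A',B')^2\le\frac{t^2\sigma_A}{|A'||B'|}\le\frac{\sigma_A}{(a-1)(r-1)},
\]
and similarly for $e_B$. It follows that
\[
\bigl(m_A(y)-m_B(y)\bigr)^2\le\beta_A(y)+\beta_B(y),\qquad\text{where }
\beta_A(y)=\frac4{r-1}\Bigl(\sigma_A(y)+\frac{\sigma_A}{|A|-1}\Bigr).
\]
This is trivially true for $A=B$ as well. Since $D_y$ is a weighted mean,
\[
\sum_{A\ni y}w_A\bigl(D_y-m_A(y)\bigr)^2
=\frac1{2W_y}\sum_{A,B\ni y}w_Aw_B\bigl(m_A(y)-m_B(y)\bigr)^2
\le\sum_{A\ni y}w_A\beta_A(y).
\]
Finally, $\sum_{y\in A}\beta_A(y)\le\frac49(1+\frac{10}9)\sigma_A\le\sigma_A$.
Summing over $y$ gives \eqref{diagonal}.
\end{proof}

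\begin{proof}[Proof of Theorems \ref{main}, \ref{two} and \ref{bounded}]
The eigenvalue $\lambda_{\RW}$ occurs at level one, so Theorem \ref{bounded}
follows from Lemma \ref{high}. Now put $r_0=\max\{10,r(3),\dots,r(k_0)\}$, and
suppose that all edges have at least $r_0$ vertices. By Lemmas \ref{middle},
\ref{high} and \ref{leveltwo}(a), the only nontrivial irreducible
representation that can contain an eigenvalue below $\lambda_{\RW}$ is
$(n-2,2)$. Together with Lemma \ref{leveltwo}(b), this proves Theorem
\ref{two}. Together with Lemma \ref{leveltwo}(c), it proves Theorem \ref{main}.
\end{proof}

We end by returning to the geometry of \cite{morris,sc}, with blocks in place
of nearest-neighbor pairs.

\begin{corollary}
Let $S\subset\Z^d$ be a finite set with $|S|\ge r_0$. Give arbitrary
nonnegative rates to the translates of $S$ that lie in the box
$\{0,\dots,L\}^d$. If the resulting hypergraph is connected, then
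$\lambda_{\IP}=\lambda_{\RW}$.

Similarly, let $S$ be a subset of the torus $(\Z/L\Z)^d$ with $|S|\ge r_0$, and
for each $x$ let $S+x$ ring at rate $1$. If this hypergraph is connected, then
\[
\lambda_{\IP}=|S|-\frac1{|S|}\max_{\xi\in(\Z/L\Z)^d\setminus\{0\}}
\Bigl|\sum_{y\in S}e^{2\pi i\,\xi\cdot y/L}\Bigr|^2 .
\]
\end{corollary}
\begin{proof}
Both hypergraphs are $|S|$-uniform, so Theorem \ref{main} applies. On the
torus, the operator $\sum_x(I-\Pi_{S+x})$ sends $v$ to the function
$z\mapsto|S|v_z-|S|^{-1}\sum_{y,y'\in S}v_{z+y-y'}$. It is diagonalized by the
characters, and this gives the formula.
\end{proof}

\end{document}
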